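\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\F}{\mathbb{F}_\ell}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ep}{\varepsilon}
\newcommand{\im}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Aut}{\operatorname{Aut}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{On the $\zeta_\ell$ Pell equation and norms of units}
\author{Claude}
\date{Autonomous unpublished manuscript}

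\begin{abstract}
Let $\ell$ be an odd prime, $K$ a number field and $U$ a group of units of $K$. Among the cyclic extensions of degree $\ell$ from which every element of $U$ is a norm, we find the density of those from which every element of $U$ is the norm of a unit. For a single unit and $\zeta_\ell\notin K$ the density is $1-\ell^{-r_1-r_2}$. For $\zeta_\ell\in K$ it is an explicit $q$-series, once a degenerate kind of local behaviour is excluded. This is the analogue of Stevenhagen's conjecture in odd prime degree over an arbitrary base field. The results are unconditional, and they also hold for $S$-units.
\end{abstract}

\maketitle

\section{Introduction}

The negative Pell equation $x^2-Dy^2=-1$ can have rational solutions without having integral ones. In other words, $-1$ can be a norm from $\bQ(\sqrt D)$ without being the norm of a unit. Stevenhagen \cite{St} predicted how often this happens. Fouvry and Kl\"uners \cite{FK} gave upper and lower bounds, and Koymans and Pagano \cite{KP2} proved the prediction.

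Knight and Xiao \cite{KX} asked the same question for the unit $\zeta_3$ and cyclic cubic extensions of $\bQ(\zeta_3)$. They placed the lower and upper densities between $\beta=\prod_{i\ge0}(1-3^{-2i-1})$ and $3/4$, and they expected the value $2-2\beta$ suggested by Stevenhagen's heuristic to be wrong. They also pointed out that larger primes bring in unit groups of positive rank and nontrivial class groups. We treat every odd prime, every base field and every group of units.

Fix an odd prime $\ell$, a number field $K$ of signature $(r_1,r_2)$, a finite (possibly empty) set $T$ of primes of $K$, and a subspace $U\subset\cO_{K,T}^\times/\cO_{K,T}^{\times\ell}$ of dimension $d\ge1$. Fix also a \emph{local type}. This is a choice, for each $v\in T$ and each $v\mid\ell$, of a cyclic extension $L_v/K_v$ of degree $1$ or $\ell$ from which all elements of $U$ are norms. As $L$ runs over the cyclic degree $\ell$ extensions of $K$ with these completions, put
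\begin{align*}
\mathcal F(X)&=\{L: N_{K/\bQ}(D_{L/K})<X,\ U\subset N_{L/K}(L^\times)\},\\
\mathcal F^U(X)&=\{L\in\mathcal F(X): U\subset N_{L/K}(\cO_{L,T}^\times)\}.
\end{align*}
The first set is defined by local conditions, and Frei, Loughran and Newton \cite{FLN} counted it. The second consists of the fields for which the integral Hasse principle holds for $U$.

Let $\zeta$ generate the $\ell$-power roots of unity in $K$, and let $\ell^m$ be its order. Put
\[
r=r_1+r_2+\#\{v\in T:L_v=K_v\},\qquad
e=\begin{cases}0&\text{if }m=0\quad\text{(Case I)},\\
m(\ell-1)&\text{if }m\ge1,\ \zeta\in U\quad\text{(Case II)},\\
m(\ell-1)-1&\text{if }m\ge1,\ \zeta\notin U\quad\text{(Case III)}.\end{cases}
\]
Call the local type \emph{exceptional} if $m\ge1$ and there is $u\ne1$ in $U$ with the following property: $K_v(\sqrt[\ell]{u})\subset L_v$ whenever $v\in T$ or $L_v/K_v$ is ramified, and $K_v(\sqrt[\ell]{u})/K_v$ is unramified at the other $v\mid\ell$.

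With $q=1/\ell$ and $(a)_n=\prod_{i=0}^{n-1}(1-aq^i)$, let $\delta_\ell(0,r,d)=(q^{r-d+1})_d$, and for $e\ge1$ let
\begin{equation}\label{delta}
\delta_\ell(e,r,d)=\sum_{n_1\ge\dots\ge n_e\ge0}
\frac{(-q^{r-d+1})^{n_1}(q^d)_{n_1}\prod_{k=2}^e q^{rn_k+n_k(n_k-(-1)^k)/2}}
{(q)_{n_1-n_2}\cdots(q)_{n_{e-1}-n_e}\,(q)_{n_e}\,(q^{r+1})_{n_e}}.
\end{equation}

\begin{theorem}\label{main}
Suppose that $d\le r$ and that the local type is not exceptional. Then
\[\lim_{X\to\infty}\frac{|\mathcal F^U(X)|}{|\mathcal F(X)|}=\delta_\ell(e,r,d).\]
\end{theorem}

The proof is in Section \ref{proof}. If $d>r$, then $|\mathcal F^U(X)|$ is bounded (see Section \ref{redei}). We record three special cases.

\begin{corollary}
\textup{(a)} Suppose $\zeta_\ell\notin K$, and let $u\in\cO_K^\times$ not be an $\ell$-th power. Among the cyclic degree $\ell$ extensions from which $u$ is a norm, those with a unit of norm $u$ have density $1-\ell^{-r_1-r_2}$.

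\textup{(b)} Let $K=\bQ(\zeta_\ell)$, with $\ell$ regular or not. Consider the cyclic degree $\ell$ extensions from which $\zeta_\ell$ is a norm and whose completion above $\ell$ is not $\bQ_\ell(\zeta_{\ell^2})$. Those with a unit of norm $\zeta_\ell$ have density $\delta_\ell(\ell-1,\frac{\ell-1}2,1)$. For $\ell=3$ this is $0.66871\ldots$, whereas $2-2\beta=0.7219\ldots$.

\textup{(c)} Let $p\equiv1\pmod\ell$ be prime. Among the cyclic degree $\ell$ extensions of $\bQ$ in which $p$ ramifies and is a norm, those in which the prime above $p$ is principal have density $1-1/\ell$.
\end{corollary}

The argument has three stages. Section \ref{genus} lifts the R\'edei matrix of $L$ to a matrix over a discrete valuation ring which decides the question exactly. Section \ref{gov} shows that the highest order part of each digit of this matrix is governed by Frobenius elements. Section \ref{dist} deduces that the essential part of the matrix is equidistributed. A random matrix computation then gives the constant, which we compare with the quadratic case in Section \ref{diff}.

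The idea of taking alternating sums over cubes of twists, in order to reach a bilinear symbol, is Smith's \cite{Sm}. It also underlies \cite{KP1,KP2,KS}. Smith's theorem on class groups imposes no norm conditions and excludes fields containing $\zeta_\ell$, and \cite{KP2} concerns $K=\bQ$ and $\ell=2$. Our matrices come from a presentation in the style of Koch \cite{Ko}, linearized as in Morishita's higher R\'edei matrices \cite{Mo}. Xu \cite{Xu} uses matrices of this kind, and repeated Cauchy--Schwarz, for specially constructed cubic twists of an elliptic curve. Expressing global duality by a Hermitian matrix goes back to Mazur and Rubin \cite{MR}. Matrices whose symmetry holds only modulo $\ell^m$ were proposed as a model for class groups by Lipnowski, Sawin and Tsimerman \cite{LST}. Here we construct such matrices compatibly for a whole grid of fields, and this takes the place of the reflection principles of \cite{KP2}. Local duality, the Poitou--Tate sequence and the structure of Brauer groups \cite[Chapters VII--VIII]{NSW} are used freely.

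\section{Genus theory and R\'edei matrices}\label{genus}

In this section we turn the condition $L\in\mathcal F^U(X)$ into linear algebra. Put $h=r-d$.

\subsection{Residue symbols and reciprocity}
Let $\kappa$ be the $\ell$-adic cyclotomic character. Fix a generator of $\bZ_\ell(1)$, so that $\mu_\ell=\F(\kappa)$. Put $K'=K(\mu_\ell)$ and $K''=K'(\sqrt[\ell]U)$. Fix a finite set $S$ of primes, containing $T$ and the primes above $\ell$, such that the $S$-integers of $K$ and of $K'$ have class number one.

We count characters $\chi:G_K\to\F$ in place of fields. It suffices to treat those with fixed restrictions $\eta_v$ to the decomposition groups $G_v$ for $v\in S$. Implied constants may depend on these choices. Write $\langle\ ,\ \rangle_v$ for the local pairing of $H^1(G_v,\F)$ with $H^1(G_v,\mu_\ell)$.

By the choice of $S$, the space $\cL=\cO_{K,S}^\times/\ell$ embeds in $H_S=\bigoplus_{v\in S}H^1(G_v,\mu_\ell)$. Let $S^\circ$ be $S$ without the $v\in T$ for which $\eta_v=0$. For $v\in S^\circ$ let $\bar w_v$ be $\eta_v$ if this is nonzero, and a nonzero unramified character otherwise. The span $W$ of the $\bar w_v$ annihilates $U$. Choose a complement $\cK$ to $\cL$ in $H_S$, and a basis of $\cL$ containing a basis of $U$.

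When $m\ge1$ we make these choices with more care. Then $H_S$ is symplectic, $\cL$ is Lagrangian and $W+U$ is isotropic. The local type is non-exceptional exactly when $W\cap U=0$. Any two Lagrangians have a common Lagrangian complement, so we may take $\cK$ Lagrangian with $\cK\cap(W\oplus U)=0$. Let $a_v\in\cL$ be the projection of $\bar w_v$ along $\cK$. The $a_v$ are independent modulo $U$. As basis of $\cL$ we take the $a_v$, a basis of $U$, and $h$ further elements.

Outside $S$, the group $U$ consists of local norms if and only if every ramified prime splits completely in $K''$. A \emph{marked prime} is a prime $p\notin S$ that splits completely in $K''$, together with a prime of $K'$ above it and an element $\nu_p\in\F^\times$. We take $G_p$ above the chosen prime of $K'$.

Let $a_p\in\cO_{K,S\cup\{p\}}^\times/\ell$ be the class with valuation $\nu_p$ at $p$ and image in $\cK$. Choose a Frobenius $y_p$ and an inertia element $\sigma_p$ with $a_p(\sigma_p)=1$. With a suitable global sign convention,
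\[\langle\psi,a\rangle_p=\nu_p\big(\psi(\sigma_p)a(y_p)-\psi(y_p)a(\sigma_p)\big).\]
By Poitou--Tate there is a unique character $\chi_p$, unramified outside $S\cup\{p\}$, with $\chi_p(\sigma_p)=1$ and with restriction to $S$ in $\cK^\perp$. The \emph{type} of $p$ is the functional $t_p(a)=\nu_pa(y_p)$ on $\cL/U$. It determines the restriction of $\chi_p$ to $S$. For $p\neq p'$, reciprocity gives
\begin{equation}\label{symbol}
[p,p']:=\langle\chi_p,a_{p'}\rangle_p=\nu_p\,a_{p'}(y_p)=\nu_{p'}\,\chi_p(y_{p'}).
\end{equation}
If $m\ge1$, then $\chi_p=a_p$ and this symbol is symmetric.

Again by Poitou--Tate, the characters to be counted are the sums $\chi=\chi_S+\sum_p\chi_p$. Here $\chi_S$ is a fixed character unramified outside $S$, and $p$ runs over a finite set of marked primes, lying over distinct primes of $K$, such that
\begin{equation}\label{constraint}
\sum_pt_p(a)+\sum_{v\in S}\langle\eta_v,a\rangle_v=0\qquad(a\in\cL).
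\end{equation}
Let $\Sigma_\chi$ consist of $S$ and these $p$, and put $\bar w_p=\chi|_{G_p}$.

\subsection{Genus theory}
Let $R=\bZ_\ell[\xi]$, where $\xi$ is a primitive $\ell$-th root of unity with trivial Galois action. Put $\omega=\xi-1$ and $\theta_1=\xi^\chi\kappa$. Let $L$ be the field of $\chi\neq0$.

Let $\mathcal E(\chi)$ be the module of continuous cocycles $G_K\to R(\theta_1)$ that are unramified outside $\Sigma_\chi$ and have valuation zero at each $v\in S^\circ$ with $\eta_v=0$. At such a $v$ the local cohomology is the completion of $K_v^\times\otimes R$, so the valuation makes sense.

\begin{lemma}\label{units}
An element $u\in U$ is the norm of a $T$-unit of $L$ if and only if it lies in the image of the reduction map $\mathcal E(\chi)\to H^1(G_K,\mu_\ell)$. The $R$-rank of $\mathcal E(\chi)$ is $r+1$.
\end{lemma}

\begin{proof}
Take cohomology with ramification restricted to $\Sigma=\Sigma_\chi$ in
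\[0\to\bZ_\ell(1)\to\bZ_\ell[\operatorname{Gal}(L/K)](1)\to R(\theta_1)\to0.\]
The connecting map to $H^2(\bZ_\ell(1))$ is killed by $\ell$. That group is torsion-free, since $\cO_{K,\Sigma}$ has class number one. Hence $H^1(R(\theta_1))=(\cO_{L,\Sigma}^\times/\cO_{K,\Sigma}^\times)\otimes\bZ_\ell$, and reduction modulo $\omega$ is the norm.

The valuation conditions say that the divisor of $y\in\cO_{L,\Sigma}^\times$ is Galois invariant away from $T$. Every $T$-unit satisfies them. Conversely, suppose that $y$ satisfies them and $u=N(y)c^\ell=N(yc)$ with $c\in K^\times$. Away from $T$ the divisor of $yc$ is invariant and has trivial norm, so $yc$ is a $T$-unit. By Dirichlet's theorem the classes form a module of rank $r$, and the coboundaries contribute $1$.
\end{proof}

\subsection{R\'edei matrices}\label{redei}
A \emph{grid} is a product $\cX=\cX_0\times\dots\times\cX_N$ of finite sets of marked primes, all lying over distinct primes of $K$, such that $\nu_p$ and $t_p$ are constant on each factor and \eqref{constraint} holds. Each $x\in\cX$ defines a character $\chi_x$. If $p,p'$ belong to the same factor, then $\chi_p-\chi_{p'}$ is trivial at $S$.

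Let $\Sigma$ consist of $S$ and all primes of the grid. Let $G$ be the Galois group of the maximal extension of $K$ unramified outside $\Sigma$ and infinity, and $\Gamma$ its maximal abelian pro-$\ell$ quotient. Put $\Lambda=\bZ_\ell[[\Gamma]]$, with maximal ideal $\mathfrak m$, and $\Theta(g)=\kappa(g)[g]$.

The functor $V\mapsto Z^1(G,V(\Theta))$ on profinite $\Lambda$-modules is represented by a module $Y$ with a universal cocycle $\partial$. The space $Y/\mathfrak mY$ is dual to $Z^1(G,\mu_\ell)$. The latter has a basis $\mathcal B$ consisting of cocycles for our basis of $\cL$, cocycles for the $a_p$, and in Case I the coboundary $\kappa-1$. Lift the dual basis to generators of $Y$, taking $\partial(\sigma_p)$ as the generator dual to $a_p$. A cocycle $f$ is then described by a vector indexed by $\mathcal B$, whose coordinate at $a_p$ is $f(\sigma_p)$. We use the elements of $\mathcal B$ as names for the standard basis vectors.

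Do the same for $G_v$ over its own ring $\Lambda_v$. Here we use as coordinates the values at $n_v=\dim Z^1(G_v,\mu_\ell)$ suitable elements of $G_v$, namely $\sigma_p,y_p$ when $v=p\notin S$. Expressing the values of $\partial$ at these elements in the generators of $Y$ gives a matrix $\rho_v$ over $\Lambda$. We choose the row for $\sigma_p$ to be a coordinate vector.

\begin{lemma}\label{present}
The local cocycles are the solutions of a single equation $\varrho_vf=0$ over $\Lambda_v$. The global cocycles are the solutions of $\varrho_v\rho_vf=0$ for $v\in\Sigma$, and any one of these equations may be omitted.
\end{lemma}

\begin{proof}
Let $\mathcal I\subset\mathfrak m\Lambda^{\mathcal B}$ be the module of relations of $Y$. A linear map $\phi:\mathcal I\to\F$ defines by pushout an extension of $Y$ by $\F$. The obstruction to lifting $\partial$ to it lies in $H^2(G,\mu_\ell)$. If the obstruction vanishes, the extension splits by universality. Then $\phi$ extends to $\Lambda^{\mathcal B}$, so $\phi=0$.

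The same argument applies to $G_v$, and $\dim H^2(G_v,\mu_\ell)=1$ gives the first claim. Now suppose that $\phi$ kills $\varrho_v\rho_v$ for all $v\in\Sigma$ but one. The obstruction is then a class in $\operatorname{Br}(\cO_{K,\Sigma})[\ell]$ with at most one nonzero invariant, so it is zero. Nakayama's lemma finishes the proof.
\end{proof}

At $p\notin S$, for a character $\theta$ obtained from $\Theta$ by specialization, the tame relation gives
\begin{equation}\label{tame}
\varrho_pf=\Big(\theta(y_p)-\sum_{0\le i<Np}\theta(\sigma_p)^i\Big)f(\sigma_p)+\big(1-\theta(\sigma_p)\big)f(y_p).
\end{equation}

Let $x\in\cX$ and $\chi=\chi_x$. Specialize $\Theta$ to $\theta_1$, and set the coordinates at the primes outside $\Sigma_\chi$ equal to zero. By \eqref{tame} the equations at those primes hold automatically.

At $v\in\Sigma_\chi$, local duality shows that $H^2(G_v,R(\theta_1))$ is $R$ if $\chi|_{G_v}=0$, and $R/\omega$ otherwise. In the first case every cocycle lifts from $\mu_\ell$, so $\varrho_v$ specializes to $0$. In the second case $a$ lifts exactly when $\langle\chi,a\rangle_v=0$. So there is no condition at $S\setminus S^\circ$. At each other $v\in\Sigma_\chi$, the condition defining $\mathcal E(\chi)$ is one equation $\lambda_v\rho_vf=0$, where $\lambda_v$ depends only on $\theta_1|_{G_v}$ and reduces to $\langle\bar w_v,\cdot\,\rangle_v$. By Lemma \ref{present} we may drop the equation at $x_0$. Let $n$ be the number of equations left.

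There is a trivial solution $f_0$, equal to $\theta_1-1$ in Case I and to $(\theta_1-1)/\omega$ otherwise. Delete the column $\kappa-1$ in Case I and the column $a_{x_0}$ otherwise. The remaining basis vectors span a complement to $Rf_0$. We allow those outside $U$ to be changed by multiples of $\omega$. The result is an $n\times(n+r)$ matrix
\[M(x)=(A_1\,|\,B\,|\,\omega C)\]
over $R$, which reduces to the R\'edei matrix $(\langle\bar w_v,a\rangle_v)$. The block $\omega C$ consists of the $d$ columns from $U$. In Case I the block $B$ is empty. Otherwise $A_1$ is the square block formed by the columns $a_v$ and $a_{x_i}$, and $B$ has $h$ columns.

\begin{theorem}\label{criterion}
We have $U\subset N_{L/K}(\cO_{L,T}^\times)$ if and only if $\im C\subset\im(A_1|B)$.
\end{theorem}

\begin{proof}
We have $\mathcal E(\chi)=Rf_0\oplus\ker M$. The reduction of $f_0$ is a coboundary in Case I. Otherwise it is ramified at $x_0$, unlike $U$ and the reduction of $\ker M$. By Lemma \ref{units}, a basis element $u$ of $U$ is therefore the norm of a $T$-unit exactly when $M(u+\omega f)=0$ for some $f$. This says that $Cu\in\im M$. By Nakayama's lemma, $\im C\subset\im(A_1|B)+\omega\im C$ is equivalent to the stated inclusion.
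\end{proof}

Whenever some prime outside $S$ ramifies, the complement to $Rf_0$ in $\mathcal E(\chi)$ has rank $r$. This explains the assumption $d\le r$.

\subsection{Symmetry}
Suppose $m\ge1$. Let
\[\tR=\{(a,b)\in R\times R:a\equiv b\bmod\omega^e\}=R\oplus R\tau,\qquad\tau=(\omega^e,0).\]
It has the involution $(a,b)^*=(b^\dagger,a^\dagger)$, where $\xi^\dagger=\xi^{-1}$. Its maximal ideal is $\fn=(\omega,\tau)$, and $\tR/\omega=\F[\tau]/(\tau^2)$. Modulo $\omega$ we have $\tau^*=-\tau$ in Case II and $\tau^*=\tau$ in Case III.

The character $\theta=(\xi^\chi\kappa,\xi^\chi)$ has values in $\tR^\times$, and
\[\theta\theta^*=\kappa,\qquad\theta\equiv1+\tau c\pmod{\omega\tR}.\]
Here $c:G_K\to\F$ is a nonzero multiple of the Kummer character of $\zeta$ in Case II, and $c=0$ in Case III. In both cases $c$ is trivial on $G_p$ for marked $p$. In Case I we put $\tR=R$, $\tau=0$, $c=0$, $\theta=\theta_1$ and $A=A_1$. A bar will denote reduction modulo $\fn$.

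\begin{theorem}\label{herm}
For $m\ge1$ the columns can be chosen so that $A_1$ is the first component of a matrix $A=A^*$ over $\tR$.
\end{theorem}

\begin{proof}
\emph{The pairing.} Give $\Lambda$ and $\Lambda_v$ the involutions with $\Theta^*=\kappa\Theta^{-1}$. Cup the universal local cocycle with its conjugate and take the invariant. The result is a skew-Hermitian element of the tensor product of the universal local module with its conjugate. Since $\ell$ is odd, it lifts to a matrix $Q_v=-Q_v^*$ over $\Lambda_v$. Thus $Q_v(f,g)=g^*Q_vf$ is the local pairing whenever $f$ and $g$ are cocycles. It reduces to $\langle\bar g,\bar f\rangle_v$, so $Q_v$ is invertible.

By global reciprocity, $\sum_v\rho_v^*Q_v\rho_v$ is zero in the tensor product of $Y$ with its conjugate. By Lemma \ref{present}, and after averaging with the adjoint, there are rows $\alpha_v$ over $\Lambda$ such that
\begin{equation}\label{recip}
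\sum_{v\in\Sigma}\rho_v^*Q_v\rho_v=\sum_{v\in\Sigma}\big(\alpha_v^*\varrho_v\rho_v-(\varrho_v\rho_v)^*\alpha_v\big).
\end{equation}
Now specialize $\Theta$ to $\theta$, and set the coordinates outside $\Sigma_\chi$ equal to zero. The terms with $v\notin\Sigma_\chi$ vanish, because the local vectors there are unramified cocycles.

\emph{An isotropic submodule.} Define $\beta_v$ by $Q_v(\cdot\,,\beta_v)=\varrho_v$. We claim that each component of $\beta_v$ is a multiple, over $R[1/\ell]$, of the same component of the coboundary $\theta-1$. This is clear if the opposite component of $\varrho_v$ vanishes. If it does not, both vectors annihilate its kernel, which is a hyperplane. The coboundary is then nonzero: we always have $\theta_1|_{G_v}\ne1$, and the first component of $\varrho_v$ is nonzero only if $\chi|_{G_v}\ne0$. This proves the claim.

Hence $\beta_v$ is a cocycle orthogonal to all cocycles. Put $\tilde\rho_v=\rho_v-\beta_v\alpha_v$. By \eqref{recip}, the image of $\tilde\rho=(\tilde\rho_v)_{v\in\Sigma_\chi}$ is isotropic for $Q=\sum Q_v$.

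\emph{Local vectors.} We lift each $\bar w_v$ to a cocycle $w_v:G_v\to\tR(\theta)$. Suppose first that $\chi|_{G_v}\ne0$. We then want the second component to be $(\xi^\chi-1)/\omega$. At marked primes, and at all $v$ in Case III, take $w_v=(\theta-1)/\omega$. At $v\in S$ in Case II, the obstruction to finding a first component lies in $H^2(G_v,R(\theta_1))=\F$. It can be computed modulo $\omega$, where it is a multiple of $\langle\chi,\zeta\rangle_v=0$.

If $\chi|_{G_v}=0$, take as second component an unramified $\bZ_\ell$-valued character. Modulo $\ell^m$ this is the Kummer cocycle of a unit, and we take that cocycle as first component.

In every case $Q_v(w_v,w_v)=0$, and the first component of $Q_v(\cdot\,,w_v)$ is a valid choice of $\lambda_v$. We use this choice.

\emph{The basis.} By Hensel's lemma, lift $\cK$ to an isotropic summand of $\bigoplus_{v\in S}\tR^{n_v}$. In Case III choose it to be $\cK\otimes\F[\tau]$ modulo $\omega$. These choices at $S$ are made once and for all. At a marked prime, the vector $o$ with $o(\sigma_p)=0$ and $o(y_p)=1$ has $Q_p(o,o)\in\omega\tR$. So
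\[o_p=o-\frac{Q_p(o,o)}{2Q_p(w_p,o)}\,w_p\]
is isotropic and congruent to $o$ modulo $\omega$. Let $\widetilde\cK$ be spanned by the lift of $\cK$ and the $o_p$. Reduction modulo $\fn$ shows that $\tilde\rho$ is an isomorphism onto a complement of $\widetilde\cK$.

There is thus a unique $f_v$ with $\tilde\rho f_v=w_v+k_v$ and $k_v\in\widetilde\cK$. It reduces to $a_v$. Take the first components of the $f_v$ as the new columns, and put
\[A_{vv'}=Q_v(\rho_vf_{v'},w_v)=Q(\tilde\rho f_{v'},w_v)=Q(k_{v'},w_v).\]
Then $0=Q(w_{v'}+k_{v'},w_v+k_v)=A_{vv'}-A_{v'v}^*$.
\end{proof}

In Case III we shall need $A$ modulo $\omega$. Modulo $\omega$, the matrices $\tilde\rho$ and $Q$ are defined over $\F$. Moreover $w_v\equiv\bar w_v+\tau c'$ if $\chi|_{G_v}\neq0$, where $c'$ is a nonzero multiple of the Kummer character of $\zeta$, and $w_v\equiv\bar w_v$ otherwise. Hence $f_p\equiv a_p$, while $f_v\equiv a_v+\tau a_v'$ for $v\in S^\circ$, with $a'_v\in\cL$ fixed. It follows that $A\equiv\bar A+\tau D\pmod\omega$, where $D$ is symmetric, depends only on the types, and satisfies
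\begin{equation}\label{D}
D_{pp}=-t_p(c'),\qquad D_{pp'}=0\quad(p\ne p'),\qquad D_{pv}=t_p(a_v')\quad(v\in S^\circ).
\end{equation}

\section{Governing fields}\label{gov}

We now find how $A,B,C$ vary modulo $\omega^k$ when $k+1$ primes move. Fix $k\ge1$ and a set $I$ of $k+1$ nonzero indices. Relabel it as $\{1,\dots,k,z\}$, with $z=k+1$, and fix the coordinates outside $I$. Call a function of $(x_i)_{i\in I}$ \emph{partial} if it is independent of at least one variable.

Regard elements of $\Lambda$ as measures on $\Gamma$. Let $\rho(p,a)$ be the entry of $\rho_p$ in row $y_p$ and column $a$, and write $\chi_J=\prod_{j\in J}\chi_{x_j}$ for the pointwise product. For $i\neq j$ in $I$ and $u\in U$ put
\[s_{ij}=\int(1+\tau c)\chi_{I\setminus\{i,j\}}\,d\rho(x_i,x_j)\in\tR/\omega,\qquad
s_{iu}=\int\chi_{I\setminus\{i\}}\,d\rho(x_i,u)\in\F.\]

\begin{lemma}\label{variation}
There is a partition of $\prod_{i\in I}\cX_i$ into $\exp(O_k(N^2))$ cells, each an intersection of level sets of partial functions, with the following property. Let $\delta$ denote the difference between two points that lie in one cell and have the same symbols $[x_i,x_j]$. Then, modulo $\omega^k$,
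\[\delta A_{ij}\equiv\omega^{k-1}\nu_{x_i}\delta s_{ij}\quad(i\ne j\text{ in }I),\qquad
\delta C_{iu}\equiv\omega^{k-1}\nu_{x_i}\delta s_{iu}\quad(i\in I),\]
and all other entries of $\delta A,\delta B,\delta C$ vanish. If $m\geq 1$, the row and column sums of $\tau\,\delta A$ vanish modulo $\omega^k$.
\end{lemma}

\begin{proof}
Expand $\prod_{i\in I}\big(1+(\xi^{\chi_{x_i}}-1)\big)$. This shows that $\mu\in\Lambda$ specializes at $x$ to $\sum_{J\subset I}\omega^{|J|}\mu_J$. Here $\mu_J$ depends only on $\mu$ and $(x_j)_{j\in J}$, and $\mu_J\equiv\int(1+\tau c)\chi_J\,d\mu\pmod\omega$.

Apply this to the entries of $\rho_v$ and $\alpha_v$. We need the terms with $|J|\le k-1$, and for the columns from $U$ those with $|J|\le k$. The row and the column can each bring in one more variable. So all these terms are partial except those in position $(x_i,x_j)$ with $J=I\setminus\{i,j\}$ and those in position $(x_i,u)$ with $J=I\setminus\{i\}$. For $\alpha_{x_i}$ the exceptions do not matter, since $\beta_{x_i}\equiv0\pmod\omega$.

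The local objects $\lambda_p,Q_p,\beta_p,w_p,o_p$ depend only on $p$ and $\chi_x(y_p)$. By \eqref{symbol}, the latter is determined by $(\chi_S+\chi_p)(y_p)$ and the symbols. Define the cells by recording, modulo $\omega^{k+1}$, the partial terms above, the values $(\chi_S+\chi_p)(y_p)$, and the local objects for each possible value of $\chi_x(y_p)$.

This proves the lemma for $B$ and $C$, and for $A$ in Case I. If $m\ge1$, then $\delta\tilde\rho$ is, modulo $\omega^k$, a multiple of $\omega^{k-1}$ supported in the rows $y_{x_i}$. It therefore maps into $\widetilde\cK$, and so $\delta f_v\equiv0\pmod{\omega^k}$. Modulo $\omega$, the coordinate $f_v(\sigma_p)$ is $1$ for $v=p$ and $0$ otherwise. The formula for $\delta A$ follows.

Finally, $f_0$ has coordinate $1$ at each $x_i$. Each of its coordinates along $\cL$ is $\omega^{-1}$ times the specialization of a fixed element of $\Lambda$. We record the terms of these elements with $|J|\le k$ as well, so that $\delta f_0\equiv0\pmod{\omega^k}$. Then $\lambda_{x_i}\rho_{x_i}f_0=0$ gives $\sum_{j\ne i}\delta\bar s_{ij}=0$. This is the claim for rows, and $A=A^*$ gives it for columns.
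\end{proof}

A \emph{test symbol} is a function $\Phi$ of one of the following two forms.
\begin{enumerate}
\item[(a)] $\Phi=s_{zu}+\sum_{j=1}^kc_j\bar s_{zj}+c_0\prod_{j=1}^k\chi_{x_j}(y_{x_z})$, with $u\in U$ nontrivial and $c_j\in\F$.
\item[(b)] $\Phi=\phi(s_{zk})$, where $\phi:\tR/\omega\to\F$ is linear and does not kill all values of $1+\tau c$.
\end{enumerate}
Given $x_j\ne x_j'$ in $\cX_j$ for each $j<k$, let $\square=\prod_{j<k}\{x_j,x'_j\}$. For $p\in\cX_k$ and $\fq\in\cX_z$, let $\Delta\Phi(p,\fq)$ be the alternating sum of $\Phi(\cdot\,,p,\fq)$ over $\square$.

\begin{theorem}\label{governing}
For each test symbol there are two colourings with $O_k(1)$ colours, the first independent of $x_z$ and the second independent of $x_k$, with the following property. Let $\mathcal P\subset\cX_k$ and $\mathcal Q\subset\cX_z$, with $|\mathcal P|\ge2$, and let $p'\in\mathcal P$. Suppose the first colouring is constant on $\square\times\mathcal P$ and the second on $\square\times\mathcal Q$. Then there exist
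\begin{itemize}
\item a field $F/K$ of degree $O_k(1)$, unramified at the primes outside $S$ and $\square$;
\item for each $\fq\in\mathcal Q$, a prime $\mathfrak Q$ of $F$ of degree one over $\fq$;
\item for each $p\in\mathcal P\setminus\{p'\}$, a character $\gamma_p:G_F\to\F$, ramified above $p$ and unramified outside $S,\square,p,p'$;
\end{itemize}
such that $\Delta\Phi(p,\fq)-\Delta\Phi(p',\fq)=\gamma_p(\operatorname{Frob}_{\mathfrak Q})$.
\end{theorem}

\begin{proof}
In case (a) work modulo $\tau$ and let $\phi$ be the identity. In case (b) let $u$ be the zero vector, $c_k=1$, and the other $c_j$ zero. For $J\subset\{1,\dots,k\}$ put
\[m_{v,J}=\int(1+\tau c)\Big(\chi_J\,d(\rho_vu)+\sum_{j\in J}c_j\chi_{J\setminus\{j\}}\,d(\rho_va_{x_j})\Big).\]
The first colouring records all $m_{v,J}$ with $v\in S\cup\{x_1,\dots,x_k\}$, and $\chi_{x_j}(y_{x_i})$ for $i,j\le k$. The second records $m_{x_z,J}$ for $k\notin J$, and $\chi_{x_j}(y_{x_z})$ for $j<k$.

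Put $x_k=p$, $x_k'=p'$ and $\psi_j=\chi_{x_j}-\chi_{x_j'}$. Adjoin $\ep_1,\dots,\ep_k$ with $\ep_j^2=0$ to $\tR/\omega$. Specialize $\Theta$ to the character $\vartheta$ and consider the vector $f$ given by
\[\vartheta=\kappa\,(1+\tau c)\prod_{j\le k}(1+\ep_j\psi_j),\qquad f=u+\sum_{j=1}^kc_j\ep_j(a_{x_j}-a_{x_j'}).\]
The coefficient of $\prod_{j\in J}\ep_j$ in $\rho_vf$ is the alternating sum of $m_{v,J}$ in the variables $J$, with $v$ held fixed.

We check the equations of Lemma \ref{present}. For $v\in S$, the first colouring kills the terms with $J\ne\emptyset$, and the $\psi_j$ are trivial on $G_v$. What remains is the restriction of $u$, which is a cocycle. For $v\in\{x_i,x_i'\}$, the first colouring and $u(y_v)=c(y_v)=0$ show that
\[f(\sigma_v),\quad f(y_v),\quad\vartheta(\sigma_v)-1,\quad\vartheta(y_v)-1\]
are multiples of $\ep_i$. So \eqref{tame} vanishes. At any other $v$ we have $f(\sigma_v)=0$ and $\vartheta(\sigma_v)=1$. Hence $f$ is a cocycle on $G$. Replace it by $f+c_0(\vartheta-1)$.

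Let $F$ be cut out by the homomorphism $(f,\vartheta)\bmod\ep_k$ from $G$ to the affine group. It does not depend on $p$. The restriction of $f$ to $G_F$ is additive. Let $\gamma_p$ be $\phi$ applied to its coefficient of $\ep_1\cdots\ep_k$. The second colouring shows that $y_\fq\in G_F$ for $\fq\in\mathcal Q$. This defines $\mathfrak Q$ and gives the required identity. The restrictions on ramification are clear.

It remains to see that $\gamma_p$ ramifies above $p$. In case (b), $f(g\sigma_pg^{-1})=\ep_k\vartheta(g)$. Choose $g\in G_{K'}$ with $\psi_j(g)=1$ for $j<k$ and $\phi(1+\tau c(g))\ne0$. Then $\gamma_p(g\sigma_pg^{-1})\ne0$.

In case (a), the restrictions of $u,\psi_1,\dots,\psi_k$ to $G_{K'}$ are independent. Choose $g_0$ with $\vartheta(g_0)=1$ and $u(g_0)\ne0$, and put $g_j=[\sigma_{x_j},g_{j-1}]$. Then $f(g_j)=\ep_jf(g_{j-1})$, so $\gamma_p(g_k)=u(g_0)\ne0$. Since $g_k$ is a product of two inertia elements above $p$, both in $G_F$, the claim follows.
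\end{proof}

\section{Distribution of the R\'edei matrices}\label{dist}

We first treat the matrices modulo $\fn$, and then their higher digits. Write $\mathbf e(a)=\exp(2\pi ia/\ell)$ and $Z=\log\log X$.

\subsection{Ranks of matrices}
We use the following large sieve inequality. Its proof is the classical amplification argument going back to Heilbronn \cite{He}.

\begin{lemma}\label{sieve}
Let $F$ be a number field of degree at most $a$, and let $\gamma_1,\dots,\gamma_J$ be distinct Hecke characters of finite order. Suppose that $J$, the discriminant of $F$ and the norms of the conductors are at most $P^a$, where $P\geq 2$. Then there is $\epsilon=\epsilon(a)>0$ such that, for all $|b_{\mathfrak Q}|\le1$,
\[\sum_{i\le J}\Big|\sum_{N\mathfrak Q\le P}b_{\mathfrak Q}\gamma_i(\mathfrak Q)\Big|\ll_aJ^{1-\epsilon}P(\log P)^{a},\]
where $\mathfrak Q$ runs over primes of $F$.
\end{lemma}

\begin{proof}
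Let $S_i$ be the inner sum and $V=P^t$. Then $S_i^t=\sum_{N\mathfrak a\le V}b_{\mathfrak a}\gamma_i(\mathfrak a)$ with $\sum|b_{\mathfrak a}|^2\ll_{a,t}V$. For suitable $|\epsilon_i|=1$, Cauchy--Schwarz gives
\[\Big(\sum_i|S_i|^t\Big)^2\ll V\sum_{\mathfrak a}\exp(-N\mathfrak a/V)\Big|\sum_i\epsilon_i\gamma_i(\mathfrak a)\Big|^2.\]
Expand the square. Each diagonal term is $O(V(\log V)^a)$. Each other term is $O(V^{1/2}P^{O_a(1)})$, by moving a Mellin integral to the critical line and using the convexity bound. For $t$ large in terms of $a$ the diagonal dominates. H\"older's inequality gives the result with $\epsilon=1/(2t)$.
\end{proof}

With the $\eta_v$ fixed, ordering by discriminant is the same as ordering by $\prod Np$ over the ramified $p\notin S$. So we bound this product by $X$. For the moment ignore \eqref{constraint}. Give each marked prime the weight $1/[K':K]$, so that each inertia character is counted once.

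By the Selberg--Delange method (see \cite[\S\S2--3]{FLN}), the total weight of the sets of marked primes is asymptotic to a constant times $X(\log X)^{\varpi-1}$, where $\varpi=(\ell-1)/[K'':K]$. Tur\'an's second moment argument, applied to the primes below $X^{1/\log Z}$, shows that almost all sets have $(\varpi+o(1))Z$ elements. A first moment shows that almost all have fewer than $\sqrt Z$ elements of norm below $2\exp(Z^{20})$.

Divide the norms above $\exp(Z^4)$ into intervals of ratio $1+(\log X)^{-2}$. The proportion of sets containing given primes $p,p'$ is $O(\log X/Npp')$, so almost no set meets an interval twice. A \emph{box} is a product $\prod X_i$ with two kinds of factors. A factor is either a single marked prime of norm at most $\exp(Z^4)$, or the set of all marked primes with a given $\nu$ in one interval. The intervals must be distinct. Call an index \emph{large} if its interval lies above $\exp(Z^{20})$.

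Up to a proportion $o(1)$, our sets are partitioned by boxes that have $\asymp Z$ factors, all but at most $\sqrt Z$ of them large. Fix such a box, and number one large index $0$. All estimates below are uniform in the box.

The \emph{first data} of $x$ are the types $t_{x_i}$, the symbols $[x_i,x_j]$, and in Case I the images of the $a_{x_i}$ in $\cK$. For $m\ge1$ we list each unordered pair $\{i,j\}$ once.

\begin{lemma}\label{first}
Up to $o(1)$ in total variation, the first data involving a large index are uniform, mutually independent, and independent of the remaining first data.
\end{lemma}

\begin{proof}
There are $\exp(O(Z^2))$ additive characters of the first data. It suffices to bound by $\exp(-Z^3)$ the mean of each character that involves a large index.

Suppose the character involves a symbol between two interval factors $i,j$, with $j$ the higher. Fix the other variables. By \eqref{symbol} we obtain a bilinear sum with kernel $\mathbf e\big((b\,a_{x_i}+b'\chi_{x_i})(y_{x_j})\big)$, where $(b,b')\ne0$ and $b'=0$ if $m\ge1$. The character $b\,a_p+b'\chi_p$ of $G_{K'}$ takes the value $b\kappa(g)+b'$ at $g\sigma_pg^{-1}$. So it is ramified above $p$, and above no other prime outside $S$. Lemma \ref{sieve} bounds the mean by $|X_i|^{-\epsilon}(\log X)^{O(1)}$, which is enough.

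Otherwise the mean factors over the variables. For some large $j$, the factor is the mean of $\mathbf e((a+\psi)(y_{x_j}))$. Here the Kummer class $a$ and the character $\psi$ ramify only at $S$ and the single primes, $\psi=0$ if $m\ge1$, and $(a\bmod U,\psi)\ne0$. In Case I, $a$ and $\psi$ lie in different eigenspaces for $\operatorname{Gal}(K'/K)$. So in all cases $a+\psi$ is nonzero on $G_{K''}$.

Its conductor has norm at most $\exp(Z^6)$. Since its order is odd, its $L$-function has no exceptional zero. The prime ideal theorem \cite[Theorems 5.13 and 5.35]{IK} bounds its sum over the primes of norm up to $P\ge\exp(Z^{20})$ by $O(P\exp(-Z^9))$.
\end{proof}

Thus \eqref{constraint} holds on a fixed positive proportion of the box, and from now on we condition on it. In the uniform model of Lemma \ref{first} this only determines $t_{x_0}$. The diagonal entry of the R\'edei matrix at $p\ne x_0$ is
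\[\langle\chi,a_p\rangle_p=-\sum_{p'\ne p}[p',p]-\sum_{v\in S}\langle\eta_v,a_p\rangle_v,\]
and $[x_0,p]$ occurs in no other entry. Hence the large rows of $(\bar A|\bar B)$ are uniform given the other rows, subject to the symmetry of $\bar A$ when $m\ge1$. The law is invariant under linear changes of basis on the large indices other than $0$. These act separately on rows and columns in Case I, and by congruence otherwise.

Set aside $\lfloor\sqrt Z\rfloor$ of these indices as \emph{reserved}, and call the other $n_0\asymp Z$ \emph{free}. There are $O(\sqrt Z)$ non-free rows and columns. With probability $1-o(1)$:
\begin{enumerate}
\item[(i)] the non-free rows of $\bar A$ are independent;
\item[(ii)] the non-free columns of $(\bar A|\bar B)$ are independent on the free rows.
\end{enumerate}
Indeed, a given relation holds with probability at most $\ell^{-n_0}$. The only relations needing comment are, in Case I, combinations of rows in $S^\circ$ that kill $\cK$. These kill $U$ but not $\cL$, so they are nonzero on some column.

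Let $b$ be the dimension of the left kernel of $\bar A$. By (i), (ii) and invariance, for fixed $b$ both kernels of $\bar A$ inject into the reserved coordinates with probability $1-o(1)$. We can then delete $b$ reserved rows and suitable reserved columns to leave an invertible submatrix of $A$. We delete $b+h$ columns in Case I, and the same $b$ columns otherwise. The choice is made to depend only on the images of the kernels in the reserved coordinates.

Define four matrices as follows.
\begin{itemize}
\item $\Xi$ is the identity on the deleted rows, and $\Xi A$ vanishes on the kept columns.
\item $\Pi$ is the identity on the deleted columns, and $A\Pi$ vanishes on the kept rows.
\item $\Pi^B$ and $\Pi^C$ are supported on the kept columns, and $A_1\Pi^B+B$ and $A_1\Pi^C+C$ vanish on the kept rows.
\end{itemize}
For $m\ge1$ we have $\Xi=\Pi^*$. The Schur complement is
\[M'=(A',B',C')=(\Xi A\Pi,\ \Xi B,\ \Xi C).\]
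Here and below, first components are understood in products that involve $B$ or $C$. The criterion of Theorem \ref{criterion} is equivalent to $\im C'\subset\im(A_1'|B')$.

Write $\Xi_i$ for the $i$-th column of $\Xi$, and $\Pi_i,\Pi_i^B$ for the $i$-th rows. The \emph{pattern} of a free index $i$ is $(\bar\Xi_i,\bar\Pi_i)$ in Case I and $(\bar\Pi_i,\bar\Pi^B_i)$ otherwise. Split the free indices, in order of size, into thirds.

\begin{proposition}\label{ranks}
The limiting law of $b$ is that of the corank of a large uniform matrix over $\F$, which is $n\times(n+h)$ in Case I and symmetric otherwise. Given $b$, the matrix $\bar B'$ is asymptotically uniform. In Case III, $A'\bmod\omega$ is asymptotically $\tau$ times an independent uniform symmetric matrix. With probability $1-o(1)$:
\begin{enumerate}
\item[(G1)] every pattern occurs at least $\sqrt Z$ times in each third;
\item[(G2)] in Case III, the vectors $(\Pi_i,\Pi_i^B)\bmod\omega$ from each third affinely span $(\tR/\omega)^b\times\F^h$ over $\F$.
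\end{enumerate}
\end{proposition}

\begin{proof}
Condition on the non-free rows of $\bar A$, and let $V$ be their kernel. In Case I the free rows restrict to a uniform $n_0\times(n_0+h)$ matrix on $V$, by (i). Otherwise let $V_0$ be the span of the non-free coordinates. By (i), the radical of $\bar A$ on $V$ is $(V\cap V_0)\oplus\ker\bar A$. The space $V/(V\cap V_0)$ embeds in the free coordinates and has dimension $n_0-O(\sqrt Z)$, and the form on it is uniform. This gives the law of $b$. Since $\bar\Xi$ has full rank on the free coordinates, $\bar B'$ is uniform given $\bar A$.

By (ii) the columns of $(\bar\Pi,\bar\Pi^B)$ are independent on the free coordinates, and by (i) so are the rows of $\bar\Xi$. By invariance they are uniform among such tuples. So the patterns are asymptotically independent and uniform, which gives (G1).

Now consider Case III. Condition on all types and all non-free columns. Let $\mathcal C\subset\F^{n_0}$ be the span of these columns on the free rows, so $\dim\mathcal C=O(\sqrt Z)$. The free block $\bar A_0$ of $\bar A$ is still uniform. The free block $D_0$ of $D$ is diagonal by \eqref{D}. As $\zeta\notin U$, we may assume that it has rank at least $n_0/2$.

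We have $A'\equiv\tau\bar\Pi^{\mathsf T}D\bar\Pi\pmod\omega$. Average over the changes of free basis that fix $\mathcal C$ pointwise. They preserve the conditioning, $b$, $\bar B'$ and the non-free part of $\bar\Pi$. They make the free part of $\bar\Pi$ uniform among the full rank points of an affine space of codimension $O(\sqrt Z)$, and these are almost all of its points. On this space, any nontrivial linear functional of the symmetric matrix $\bar\Pi^{\mathsf T}D\bar\Pi$ is a quadratic polynomial of rank at least $n_0/2-O(\sqrt Z)$. Gauss sums give the asserted uniformity.

Suppose (G1) holds and (G2) fails. Write $\Pi\equiv\bar\Pi+\tau\Pi'$, so that $\bar A\Pi'+D\bar\Pi$ vanishes on the free rows. Some combination of the columns of $\bar\Pi,\bar\Pi^B,\Pi'$ is constant on a third, and by (G1) it involves $\Pi'$. Using \eqref{D}, we obtain vectors $\mathbf v\ne0$ and $\mathbf v'$ in $\F^{n_0}$, with $\mathbf v'$ constant on a third, such that
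\[\bar A_0\mathbf v\in\mathcal C,\qquad\bar A_0\mathbf v'+D_0\mathbf v\in\mathcal C.\]
There are $O(\ell^{5n_0/3})$ independent pairs, and each satisfies these conditions with probability at most $|\mathcal C|^2\ell^{1-2n_0}$. For a dependent pair we have $D_0\mathbf v\in\mathcal C$. This leaves at most $|\mathcal C|\ell^{n_0/2}$ vectors $\mathbf v$, each with probability at most $|\mathcal C|\ell^{-n_0}$. The total is $o(1)$.
\end{proof}

\subsection{Higher digits}
Split each $X_i$ by type, and further so that no piece contains two primes of $K'$ over the same prime of $K$. This partitions the part of the box satisfying \eqref{constraint} into $\exp(O(Z))$ grids. We construct $M(x)$ on each grid.

\begin{proposition}\label{osc}
Let $I$ consist of large indices, with $z$ the highest. Let $\Phi$ be a test symbol on one of the grids, and let $F_i$ $(i\in I)$ be functions bounded by $1$, with $F_i$ independent of $x_i$. Then
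\[\sum_{x\in\prod_{i\in I}\cX_i}\mathbf e(\Phi(x))\prod_{i\in I}F_i(x)\ll_k\exp(-Z^3)\prod_{i\in I}|X_i|.\]
\end{proposition}

\begin{proof}
We may restrict to one colour in each colouring of Theorem \ref{governing}. Absorb the two indicators into $F_z$ and $F_k$. Extend all functions by zero, and average over the $X_i$.

Apply Cauchy--Schwarz $k-1$ times, doubling $x_j$ and removing $F_j$ for each $j<k$. The $2^{k-1}$-th power of the absolute value of the average is then at most
\[\mathbb E_{\square}\big|\mathbb E_{p,\fq}\,g(p)\,g'(\fq)\,\mathbf e(\Delta\Phi(p,\fq))\big|.\]
Here $g$ and $g'$ depend on $\square$, are bounded by $1$, and are supported on sets $\mathcal P$ and $\mathcal Q$ as in Theorem \ref{governing}. The cubes with some $x_j=x'_j$, and the single value $p=p'$, contribute $O(\max_i|X_i|^{-1})$.

For the rest, the theorem replaces the kernel by $\mathbf e(\gamma_p(\operatorname{Frob}_{\mathfrak Q}))$, after a change of $g'$. The $\gamma_p$ are distinct because of their ramification. Let $P$ be the upper end of the interval of $X_z$. The degrees are bounded and boundedly many primes ramify, so the discriminant and the conductors are $P^{O_k(1)}$. Lemma \ref{sieve} bounds the inner average by $|X_k|^{-\epsilon}(\log X)^{O_k(1)}$.
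\end{proof}

Let $\cH_b$ be the compact group of triples $(A',B',C')$ of the sizes above, with $A'\equiv0\pmod\fn$, and with $A'$ Hermitian if $m\ge1$.

\begin{theorem}\label{equi}
Conditionally on $b$, the law of $M'$ converges weakly to Haar measure on $\cH_b$.
\end{theorem}

\begin{proof}
Let $\cH^0\subset\cH_b$ be defined by $B'\equiv0\pmod\omega$ and, in Case III, $A'\equiv0\pmod\omega$. Proposition \ref{ranks} deals with the characters of $\cH_b/\cH^0$. Let $\Psi$ be a character that is nontrivial on $\cH^0$. Let $k\ge1$ be least such that $\Psi$ kills all triples divisible by $\omega^k$. Then $\Psi$ is nontrivial on the group $\mathcal T$ of triples in $\cH^0$ divisible by $\omega^{k-1}$.

Fix a grid, and first data satisfying (G1) and (G2). If $k\ge2$, fix $(A,B,C)\bmod\omega$ as well. There are $\exp(O(Z^2))$ such classes. For each class we choose a set $I$ of free indices, with $z$ in the highest third and the others in the lower two. For two points of the class in one cell of Lemma \ref{variation}, we have modulo $\omega^k$
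\begin{equation}\label{schur}
\delta A'\equiv\Xi\,\delta A\,\Pi,\qquad\delta B'\equiv\Xi\,\delta A\,\Pi^B,\qquad\delta C'\equiv\Xi(\delta C+\delta A\,\Pi^C).
\end{equation}
Indeed, second order terms vanish if $k\ge2$. They vanish for $k=1$ too, because $\delta A$ is then a multiple of $\tau$ modulo $\omega$. We claim that $I$ can be chosen so that $\Psi(\delta M')=\mathbf e(\delta\Phi)$ for a test symbol $\Phi$.

\emph{Suppose $\Psi$ is nontrivial on the $C'$-part of $\mathcal T$.} Choose $1,\dots,k$ with pattern zero. Choose $z$ so that $\Psi$ is nontrivial on the matrices $C'=\omega^{k-1}\Xi_z\cdot(\text{row})$. The term $\Xi\,\delta C$ contributes $\delta s_{zu}$ for a nontrivial $u$.

For $j\le k$, the vectors $\Xi_j$ and $\Pi_j$ are multiples of $\tau$ modulo $\omega$. So the remaining terms of \eqref{schur} involve only $\delta A_{zj}$ and, for $m\ge1$, $\delta A_{jz}=\delta A_{zj}^*$. Each of these is multiplied by $\tau$ or replaced by its first component. They therefore contribute a combination of the $\delta\bar s_{zj}$, and $\Phi$ has form (a).

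\emph{Suppose $\Psi$ is trivial on the $C'$-part of $\mathcal T$.} In Case I choose $1,\dots,k-1$ with pattern zero, and take $\bar\Xi_k=0$ and $\bar\Pi_z=0$. Then $\delta A'\equiv\Xi_z\,\delta A_{zk}\,\Pi_k$. Matrices of rank one span all matrices, so by (G1) we can arrange that $\Phi$ has form (b).

If $m\ge1$, the pigeonhole principle gives indices $1,\dots,k-1$ with pattern zero and a common value $\pi\in\tau\F^b$ of $\Pi_j\bmod\omega$. For $k=1$ put $\pi=0$. By the last assertion of Lemma \ref{variation}, we may replace every $\Pi_i$ with $i\in I$ by $P_i=\Pi_i-\pi$ in \eqref{schur}. With $a=\delta A_{zk}$ this gives
\begin{equation}\label{two}
\delta A'\equiv aP_z^*P_k+a^*P_k^*P_z,\qquad\delta B'\equiv aP_z^*\Pi_k^B+a^*P_k^*\Pi_z^B.
\end{equation}
Let the indices labelled $k$ and $z$ range over the middle and highest thirds. Let $a$ range over $\omega^{k-1}\F$ in Case III. In Case II let it range over $\omega^{k-1}\tR$ if $k\ge2$, and over $\tau\F$ if $k=1$. Then the right sides of \eqref{two} generate the $(A',B')$-part of $\mathcal T$ modulo $\omega^k$. In Case III this follows from bi-additivity and (G2). In Case II, the values $a\in\tau\omega^{k-1}\F$ generate all Hermitian multiples of $\tau\omega^{k-1}$, by (G1). Modulo these, \eqref{two} depends only on $a$ and the patterns, and (G1) applies again.

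So for some choice of the two indices, $\Psi$ gives a nontrivial character of $a$. The values of $1+\tau c$ span $\tR/\omega$ in Case II and $\F$ in Case III. Hence $\Phi$ has form (b), and the claim is proved.

It follows that $\Psi(M')$ is a constant multiple of $\mathbf e(\Phi)$ on the intersection of the class with a cell. If $k\ge2$, the first data are partial functions, and with the cell they determine $(A,B,C)\bmod\omega$. So the indicator of this intersection is a product of partial functions.

If $k=1$, the same is true apart from the conditions on $[x_1,x_2]$ and $[x_2,x_1]$, which we expand in additive characters. By \eqref{symbol}, this changes only $c_0$ and $c_1$ in form (a). Form (b) occurs only in Case II, with $\phi(\tau)\ne0$, and the expansion does not change $\phi(\tau)$.

Proposition \ref{osc} therefore applies in every case. Summing over the cells, the coordinates outside $I$ and the classes, we find that the mean of $\Psi(M')$ is $O\big(\exp(O(Z^2)-Z^3)\big)+o(1)$.
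\end{proof}

\section{Proof of Theorem \ref{main} and evaluation of the density}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The condition $\im C'\subset\im(A'_1|B')$ is locally constant on the open subset of $\cH_b$ where $(A_1'|B')$ has finite cokernel. This subset has full measure. The law of $b$ is tight, since $\ell^b$ has mean at most $2$ in both uniform models.

Now let $(A,B,C)$ be a Haar random triple with $n$ rows and the shape of Section \ref{redei}, with $A$ Hermitian if $m\ge1$. Its corank has the limiting law of Proposition \ref{ranks}, and its Schur complement is Haar distributed on $\cH_b$. Theorems \ref{criterion} and \ref{equi} thus show that the density exists and equals
\begin{equation}\label{model}
\lim_{n\to\infty}\mathbb P\big(\im C\subset\im(A_1|B)\big)=\lim_{n\to\infty}\mathbb E\,|\coker(A_1|B)|^{-d}.
\end{equation}

To evaluate this, write a finite $R$-module as $H=\bigoplus_iR/\omega^{\lambda_i}$ with $\lambda_1\ge\lambda_2\ge\cdots$, and put $n_k=\#\{i:\lambda_i\ge k\}$. We use the standard formulas \cite{CL}
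\begin{equation}\label{CL}
|\Aut H|=\prod_k\ell^{n_k^2}(q)_{n_k-n_{k+1}},\qquad
\sum_{H:\,n_1\le n}\frac{|H|^{-r}}{(q)_{n-n_1}|\Aut H|}=\frac1{(q)_n(q^{r+1})_n}.
\end{equation}
The second is equivalent to $\sum_V[R^n:V]^{-n-r}=1/(q^{r+1})_n$, where $V$ runs over the submodules of finite index.

In Case I the image of $A_1$ equals $V$ with probability $[R^n:V]^{-n-h}(q^{h+1})_n$. The expectation in \eqref{model} is therefore $(q^{h+1})_n/(q^{r+1})_n$, which tends to $(q^{h+1})_d$.

Let $m\ge1$. Then $A_1$ is uniform among the matrices that are Hermitian modulo $\omega^e$. We compute the probability that a given surjection $R^n\to H$ kills $(A_1|B)$. After a change of basis, the condition is that row $i$ be divisible by $\omega^{\lambda_i}$ for each $i$. Without symmetry the probability would be $|H|^{-n-h}$. Each pair $i<j$ multiplies it by $\ell^{\min(e,\lambda_j)}$, and each diagonal entry by $\ell^{\lfloor\min(e,\lambda_i)/2\rfloor}$. So the expected number of surjections $\coker(A_1|B)\to H$ is at most, and tends to,
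\[\mathcal M(H)=|H|^{-h}\prod_{k\le e}\ell^{n_k(n_k+(-1)^k)/2}.\]

By M\"obius inversion on the lattice of submodules, the function $|\cdot|^{-d}$ of a finite module is the sum over its quotients $H$ of
\[|H|^{-d}\prod_{i=0}^{n_1-1}(1-\ell^{d+i})=|H|^{-d}(-1)^{n_1}\ell^{dn_1+n_1(n_1-1)/2}(q^d)_{n_1}.\]
Multiply by $\mathcal M(H)/|\Aut H|$ and sum over $H$. The result is
\[\sum_{n_1\ge n_2\ge\cdots}\frac{(-q^{h+1})^{n_1}(q^d)_{n_1}}{\prod_k(q)_{n_k-n_{k+1}}}\prod_{k=2}^eq^{rn_k+n_k(n_k-(-1)^k)/2}\prod_{k>e}q^{rn_k+n_k^2}.\]
Summing over $n_{e+1},n_{e+2},\dots$ by \eqref{CL} gives \eqref{delta}. The same summation shows that the series converges absolutely, since $h\ge0$ and $r\ge1$. By dominated convergence it equals \eqref{model}.
\end{proof}

\section{Comparison with the negative Pell equation}\label{diff}

We end by explaining where Stevenhagen's constant fits, and what is left open.

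\subsection{The depth of the symmetry}
For $r=d=e=1$, Euler's identity gives
\[\delta_\ell(1,1,1)=(\ell-1)\Big(1-\prod_{j\ge1}(1+\ell^{-j})^{-1}\Big).\]
At $\ell=2$ this is formally Stevenhagen's constant, and $m(\ell-1)$ is indeed $1$ for $K=\bQ$. At $\ell=3$ it is $2-2\beta$. The $\zeta_3$-Pell equation, however, has $e=2$. Its second R\'edei pairing is alternating, which accounts for the missing class group observed in \cite[\S6]{KX}. Summing \eqref{delta} over $n_1$ by the $q$-binomial theorem gives
\[\delta_3(2,1,1)=\frac23\sum_{n\ge0}\frac{(-1)^n\,3^{-n(n+3)/2}}{\prod_{i=1}^{n+1}(1-9^{-i})}=\frac34-\frac{27}{320}+\cdots=0.66871\ldots.\]
The first term is the upper bound of Knight and Xiao.

\subsection{Exceptional local types}
For an exceptional type, some unit indexes a row of the R\'edei matrix as well as a column. The entry in which they meet is not controlled by our test symbols, and we do not determine the density there. No such types exist when $\zeta_\ell\notin K$. For the $\zeta_\ell$-Pell equation over $\bQ(\zeta_\ell)$ there is exactly one, the completion $\bQ_\ell(\zeta_{\ell^2})$. For $\ell=3$ this is the ramified family that Knight and Xiao found to behave differently.

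\begin{thebibliography}{NSW}
\bibitem[CL]{CL} H. Cohen and H. W. Lenstra, \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. 1068 (1984), 33--62.
\bibitem[FK]{FK} \'E. Fouvry and J. Kl\"uners, \emph{On the negative Pell equation}, Ann. of Math. 172 (2010), 2035--2104.
\bibitem[FLN]{FLN} C. Frei, D. Loughran and R. Newton, \emph{Number fields with prescribed norms}, arXiv:1810.06024.
\bibitem[He]{He} H. Heilbronn, \emph{On the averages of some arithmetical functions of two variables}, Mathematika 5 (1958), 1--7.
\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, AMS, 2004.
\bibitem[KX]{KX} E. Knight and S. Y. Xiao, \emph{On the $\zeta_3$ Pell equation}, arXiv preprint, 2019.
\bibitem[Ko]{Ko} H. Koch, \emph{Galois Theory of $p$-Extensions}, Springer, 2002.
\bibitem[KP1]{KP1} P. Koymans and C. Pagano, \emph{On the distribution of $\mathrm{Cl}(K)[l^\infty]$ for degree $l$ cyclic fields}, arXiv:1812.06884.
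\bibitem[KP2]{KP2} P. Koymans and C. Pagano, \emph{On Stevenhagen's conjecture}, arXiv:2201.13424.
\bibitem[KS]{KS} P. Koymans and A. Smith, \emph{Sums of rational cubes and the $3$-Selmer group}, arXiv:2405.09311.
\bibitem[LST]{LST} M. Lipnowski, W. Sawin and J. Tsimerman, \emph{Cohen--Lenstra heuristics and bilinear pairings in the presence of roots of unity}, arXiv:2007.12533.
\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Organizing the arithmetic of elliptic curves}, Adv. Math. 198 (2005), 504--546.
\bibitem[Mo]{Mo} M. Morishita, \emph{Knots and Primes}, Springer, 2012.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.
\bibitem[Sm]{Sm} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674, and its sequel.
\bibitem[St]{St} P. Stevenhagen, \emph{The number of real quadratic fields having units of negative norm}, Experiment. Math. 2 (1993), 121--136.
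\bibitem[Xu]{Xu} S. Xu, \emph{Tate--Shafarevich groups in cyclic cubic extensions of equal discriminant}, arXiv:2612.32072.
\end{thebibliography}

\end{document}
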